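\documentclass[reqno,10pt]{amsart}
\usepackage[hmargin=2cm,top=2cm,bottom=2cm,includehead]{geometry}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\pa}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\fh}{\mathfrak h}
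\newcommand{\fm}{\mathfrak m}
\newcommand{\sg}{\mathsf g}
\newcommand{\se}{\mathsf e}
\newcommand{\fin}{f_{\rm in}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Landau Damping without Entropy Production]{M\"obius Echo Cascades and\\ Landau Damping without Entropy Production}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the Gevrey theory of Landau damping, a non-stationary solution of the Vlasov--Poisson system converges only weakly, and its limit has strictly larger entropy. We prove that an arbitrarily small smooth perturbation removes this loss of compactness. Let $\cZ$ be the closure, in the Schwartz topology on $\T\times\R$, of the positive data whose field decays rapidly and satisfies a scale-invariant smallness condition. This set contains all positive Schwartz data that are small Gevrey-3 perturbations of a Penrose-stable equilibrium. Every solution starting in $\cZ$ converges weakly to a homogeneous state $f_\infty(v)$. For a residual set of data in $\cZ$, the solution is non-stationary and
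\[
\lim_{t\to\infty}\|f(t)-f_\infty\|_{L^q_{x,v}}=0,\qquad 1\le q<\infty .
\]
Thus no entropy is produced. The limit has no positive Sobolev regularity on any interval, and the field tends to zero without being $O(1/t)$. The proof uses well-separated echo cascades, each ending in a pulse that acts on the profile as a M\"obius transformation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the Vlasov--Poisson system on $\T_x\times\R_v$, with $\T=\R/2\pi\Z$:
\begin{equation}\label{VP}
\left\{\begin{aligned}
&\pa_tf+v\pa_xf+E\pa_vf=0,\qquad f(0)=\fin\ge0,\\
&\pa_xE=\rho-\frac1{2\pi}\int_\T\rho\,dx,\qquad\int_\T E\,dx=0,\qquad\rho=\int_\R f\,dv .
\end{aligned}\right.
\end{equation}
The kinetic profile is $g(t,z,v)=f(t,z+tv,v)$. In one dimension $\|E\|_\infty\le\|\fin\|_{L^1}$. It is classical that Schwartz data have unique global Schwartz solutions, which depend continuously on the data on bounded time intervals.

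\subsection{Landau damping, loss of compactness, and plasma echoes}

Mouhot and Villani \cite{MV} proved that small analytic perturbations of a Penrose-stable equilibrium are damped: the field decays and $g(t)$ converges to a smooth $g_\infty(z,v)$. The theorem was extended to Gevrey classes in \cite{BMM,GNR}, and to Gevrey-3 by Ionescu, Pausader, Wang, and Widmayer \cite{IPWW}. The distribution $f(t)$ converges weakly to the spatial average $f_\infty$ of $g_\infty$, and
\[
\|\fin\|_{L^2}^2-\|f_\infty\|_{L^2}^2=\|g_\infty-f_\infty\|^2_{L^2}.
\]
The map $\fin\mapsto g_\infty$ is injective \cite[Theorem 1.1(ii)]{IPWW}, so the right side is positive for every sufficiently small Gevrey-3 perturbation that is not stationary. Such a solution has a non-precompact orbit, and the entropy $-\iint f\log f$ jumps up at $t=\infty$.

Loss of compactness is the usual explanation of irreversibility in conservative transport equations. For the two-dimensional Euler equations, \v Sver\'ak conjectured that generic orbits are not precompact in $L^2$; see \cite[Section 2]{GSV} and \cite{DE}. Damping theorems such as \cite{BM,IJ} are the main evidence, and they too are set in Gevrey classes. This leaves two questions for \eqref{VP} in the smooth category. \emph{Can a non-stationary solution that starts close to a stable equilibrium converge strongly? If so, are such solutions exceptional among the damped ones?} To our knowledge neither question has been answered.

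Below Gevrey-3, the known results concern other phenomena. Lin and Zeng \cite{LZ} found BGK waves in $H^s$ neighborhoods of equilibria for $s<3/2$. Bedrossian \cite{Bed} constructed long nonlinear echo chains from Sobolev data. Zillinger \cite{Zil} studied chains in the linearization around field-free waves. Related chains were built for the Couette flow in \cite{DM} and for weak collisions in \cite{ZZ}. The closest work is that of Luo \cite{Luo}, who inserts infinitely many cascades in one solution and obtains a profile that diverges in $H^{1000}$. That profile converges in $H^{18}$ to a spatially inhomogeneous state, so $f(t)$ still converges only weakly.

Our starting point is the central idea of \cite{Luo}. A persistent wave amplifies a tiny perturbation at a very late time, and this can be repeated at separated scales, each time around the solution already constructed. We let each cascade grow until it changes the profile by a fixed amount. The cascades then consume the wave that drives them.

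\subsection{Main result and its interpretation}

Let $\cD$ be the set of strictly positive $\fin\in\cS(\T\times\R)$ whose field satisfies
\begin{equation}\label{defD}
\sup_{t\ge0}t^n\|E(t)\|_{C^n}<\infty\quad\text{for all }n,\qquad
\sup_{t\ge0}\,(1+t)\int_t^\infty\|\pa_xE(s)\|_\infty\,ds<\frac18 .
\end{equation}
Let $\cZ$ be the closure of $\cD$ in $\cS(\T\times\R)$. It is a complete metric space. Every positive homogeneous Schwartz function, in particular the Maxwellian, belongs to $\cD$.

\begin{thm}[Generic strong relaxation]\label{T1}
For every $\fin\in\cZ$, we have $\|E(t)\|_\infty\to0$, and $f(t)$ converges weakly in $L^2$ to a function $f_\infty(v)$. For all $\fin$ in a dense $G_\delta$ subset of $\cZ$, the following hold.
\begin{enumerate}[(i)]
\item $\|f(t)-f_\infty\|_{L^q(\T\times\R)}\to0$ for every $1\le q<\infty$. In particular, $f_\infty$ is a rearrangement of $\fin$ and has the same entropy.
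\item $f_\infty\notin H^\sigma(I)$ for every $\sigma>0$ and every open interval $I$. Moreover, $\|g(t)\|_{H^\sigma}\to\infty$ for every $\sigma>0$.
\item $\limsup_{t\to\infty}t\|E(t)\|_{L^2}=\infty$. In particular, the solution is not stationary.
\end{enumerate}
\end{thm}

By \cite[Theorem 1.1(i)]{IPWW}, a neutral perturbation of small size $\epsilon$ in a weighted Gevrey-3 norm of a Gevrey-3 Penrose-stable equilibrium has a density bounded by $C\epsilon e^{-c\<t\>^{1/3}}$ in a Gevrey-3 norm. Hence \eqref{defD} holds, and we obtain the following consequence.

\begin{cor}\label{C1}
Let $\fin$ be positive and Schwartz, and a sufficiently small neutral Gevrey-3 perturbation of an equilibrium as in \cite[Theorem 1.1]{IPWW}. Every Schwartz neighborhood of $\fin$ contains nonnegative data satisfying (i)--(iii). Unless $\fin$ is homogeneous, the map $\cZ\to L^2$ that sends a datum to $f_\infty$ is discontinuous at $\fin$.
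\end{cor}

\begin{rmk}
The first question above has a positive answer. The second has a negative answer in $\cZ$, where the solutions that lose compactness form a meagre set. The residual statement is relative to $\cZ$. We do not claim that $\cZ$ has interior points in $\cS$.
\end{rmk}

\begin{rmk}
Since the $L^2$ norm is conserved, the range $\sigma>0$ in (ii) is optimal. It should be compared with $\sigma=1000$ in \cite{Luo}. Our data are less regular: they are Schwartz, while those of \cite{Luo} are Gevrey-3 with a critical radius.
\end{rmk}

\begin{rmk}
Multiplying by a normalized Gaussian in the transverse velocities gives solutions with (i)--(iii) on $\T^d\times\R^d$, arbitrarily close to the Maxwellian, for every $d$. The theorem itself uses no Penrose condition.
\end{rmk}

\subsection{The M\"obius kick and new ingredients}

Let $F(z,v)$ be the profile of a solution whose field has died out. A short pulse at time $A\gg1$ that changes velocities by $A^{-1}a(x)$ replaces $F$ by $F(z+a(z+Av),v)$. For a general $a$, the new profile contains harmonics that unmix later and create a field much larger than the pulse. We choose, with $0\le\kappa<1$,
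\begin{equation}\label{mob}
B(\zeta)=\frac{\zeta+\kappa}{1+\kappa\zeta},\qquad e^{i(y+a(y))}=B(e^{iy}),\qquad
a(y)=\sum_{k\ne0}\frac{(-\kappa)^{|k|}}{ik}e^{iky}.
\end{equation}
For $l\ge1$, the mode $e^{ilz}$ becomes $e^{-ilAv}B(e^{i(z+Av)})^l$. Since $B$ is holomorphic in the disc, only the frequencies $(n,(n-l)A)$ with $n\ge0$ occur. For $n\geq1$, the critical time $(1-l/n)A$ has already passed, so no echo follows. The term $n=0$ has amplitude $\kappa^l$, so a definite part of the wave passes to the spatial average.

The pulse must be produced by the plasma. Its first harmonic is the echo of a pulse of mode $2$ and size $A^{-2}$ at time $A/2$. That pulse is the echo of one of mode $3$ and size $A^{-3}$ at time $A/3$, and so on. Hence the datum changes by less than any power of $A^{-1}$.

Three ingredients make this rigorous.
\begin{enumerate}[(i)]
\item We prescribe the field and solve for the datum. No forward stability estimate is then needed. This step inverts an X-ray transform along characteristics. It follows the scheme of Pestov and Uhlmann \cite{PU} and uses an energy identity of Mukhometov's type \cite{Muk}. Conjugate points are excluded by the second condition in \eqref{defD}, which is Hille's criterion \cite{Hille}.
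\item We show that the linearized density response around a M\"obius kick is a product of two Toeplitz operators and is onto. M\"obius maps play a related role for coupled phase oscillators \cite{MMS}.
\item We use the conformal invariance of the Dirichlet integral to show that repeated kicks exhaust the wave.
\end{enumerate}

\subsection{Strategy of the proof}\

\smallskip\noindent\emph{Step 1: a nondegenerate background.}
We approximate a datum in $\cD$ by one whose field vanishes for large times and whose profile carries a wave at every velocity.

\smallskip\noindent\emph{Step 2: one cascade.}
We add a M\"obius pulse at time $A$ and correct it by weaker pulses at rational multiples of $A$. The error in the Poisson equation becomes $O(A^{-n})$ for all $n$, and a change of datum removes it.

\smallskip\noindent\emph{Step 3: iteration.}
Successive cascades make the inhomogeneous part of the profile arbitrarily small in $L^2$.

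\smallskip\noindent\emph{Step 4: category.}
The defect $\|\fin\|_{L^2}^2-\|f_\infty\|_{L^2}^2$ is upper semicontinuous on $\cZ$. Baire's theorem concludes the proof.

\subsection{Notation and conventions}

We write $\hat\psi(t,k)$ and $F_l(v)$ for spatial Fourier coefficients, normalized so that $F_0$ is the spatial average. Fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$. Put $\chi_0(v)=1-\chi(|v|/2)$. The Wiener norm $\|\kappa\|_{\mathcal A}=\frac1{2\pi}\int|\int\kappa e^{-iv\xi}dv|\,d\xi$ is submultiplicative and dilation invariant.

Let $\cS_0$ be the space of real Schwartz functions of $(t,x)\in\R\times\T$ that have zero mean in $x$ and vanish for $t\le\frac12$. We use the norms
\[
\|\psi\|_n^2=\sum_{j\le n}\sum_{k\neq0}\int\<k\>^{2n}\<t\>^{2n}|\pa_t^j\hat\psi(t,k)|^2dt .
\]
The symbol space $S^p$ consists of the smooth $u(z,v)$ with $\sup\<v\>^{p+j}|\pa_z^i\pa_v^ju|<\infty$ for all $i,j$.

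A \emph{field} is a function $E\in\cS_0$ with
\[
\fh(E):=\sup_{t>0}\,t\int_t^\infty\|E_x(s)\|_\infty ds<\frac18 .
\]
We put $\fm(E)=\int t\|E_x(t)\|_\infty dt\geq\fh(E)$. The flow $\Phi_t(z,v)=(X,V)$ is defined by $\dot X=V$, $\dot V=E(t,X)$, $\Phi_0={\rm id}$. Since $\|E\|_\infty\le\pi\|E_x\|_\infty$, velocities change by at most $1$. The scattering map is $\Sigma_E=\lim_{t\to\infty}(X-tV,V)$. The mean-zero part of the density of $u\circ\Phi_t^{-1}$ is denoted by $\rho_E[u]$:
\begin{equation}\label{dens}
\widehat{\rho_E[u]}(t,k)=\frac1{2\pi}\iint u\,e^{-ikX(t)}\,dz\,dv,\qquad k\ne0 .
\end{equation}
A pair $(u,E)$ is \emph{exact} if $\rho_E[u]=\pa_xE$ for $t\ge1$. Then $u\circ\Phi_{t+1}^{-1}$ solves \eqref{VP}, with datum $u\circ\Phi_1^{-1}$. The \emph{profile} of the pair is $F=u\circ\Sigma_E^{-1}$.

Most objects depend on a large parameter $A$. A family in a Fr\'echet space is \emph{moderate} if each seminorm is $O(A^C)$ for some $C$. It is \emph{negligible} if each seminorm is $O(A^{-n})$ for all $n$. A family of linear maps is moderate if each seminorm of the image is $\ls A^C$ times some seminorm of the argument. A family of fields is \emph{regular} if it is moderate in $\cS_0$ and $\fm$ is bounded. A single field is a regular family, and in that case the moderate maps below are simply continuous. Exponents $C$ and implicit constants may depend on the number of derivatives, but never on $A$.

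``Interpolation'' refers to taking geometric means of bounds and to the inequality
\[
\|\nabla^jh\|_\infty\ls\|h\|_\infty^{1-j/n}\|h\|_{C^n}^{j/n}
\]
on unit cubes. For example, a moderate family in $\cS_0$ is negligible if $|\hat r(t,k)|\ls A^{-n}\<k\>\<t\>$ for all $n$.

\subsection{The single-cascade proposition}

Fix an integer $p\ge4$. For a profile $F$, put
\[
G(z,v)=\sum_{l\ge1}ilF_l(v)e^{ilz},\qquad\text{so that}\quad\pa_zF=G+\overline G .
\]
An exact pair $(u,E)$ is \emph{admissible} if $E$ has compact support, $u\in S^p$, $u\ge c\<v\>^{-p}$ for some $c>0$, and
\begin{equation}\label{ND}
|G|+|\pa_zG|>0\ \text{ everywhere},\qquad|G|\ge c\<v\>^{-p}\ \text{ for large }|v| .
\end{equation}

\begin{prop}\label{P1}
Let $(u,E)$ be admissible, with profile $F$. Let $0\le\kappa\in C_c^\infty(\R)$ satisfy $\|\kappa\|_{\mathcal A}\le\frac1{20}$, and define $a(y,v)$ by \eqref{mob} with $\kappa=\kappa(v)$. For all large $A$ there is an admissible pair $(u^A,E+e^A)$, with $e^A$ supported in $\frac12A^{1/2}\le t\le A^2$, such that $u^A-u$ is negligible in $S^p$. As $A\to\infty$, its profile $F^A$ satisfies
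\begin{equation}\label{newprofile}
\sup_{z,v}\,\<v\>^p\big|\pa_z^j\big[F^A(z,v)-F(z+a(z+Av,v),v)\big]\big|\to0\qquad\text{for all }j\ge0 .
\end{equation}
Moreover,
\begin{equation}\label{pulse}
A\,|\widehat{e^A}(A,1)|\to\frac1{2\pi}\int\kappa\,dv .
\end{equation}
\end{prop}

\subsection{Organization of the paper}
Section 2 contains estimates for transport in a prescribed field. Section 3 recovers a datum from its density. Section 4 analyzes the linearization around a M\"obius kick. Section 5 proves Proposition \ref{P1}, and Section 6 proves Theorem \ref{T1}.

\section{Estimates for transport in a prescribed field}

In this section and the next, $E$ ranges over a regular family of fields.

\subsection{Jacobi fields}

\begin{lem}\label{Ljac}
Along any characteristic, let $J$ solve $\ddot J=E_x(t,X)J$ with $(J,\dot J)\to(1,0)$ as $t\to\infty$. Then $J>0$, $|\log J|\le2\fm$, and $\nu:=\dot J/J$ is bounded in terms of $\fm$. The solution $\sg(\cdot,\tau)$ with Cauchy data $(0,1)$ at time $\tau$ satisfies
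\begin{equation}\label{green}
e^{-8\fm}\le\frac{\sg(t,\tau)}{t-\tau}\le e^{8\fm},\qquad t,\tau\ge0 .
\end{equation}
\end{lem}

\begin{proof}
For large $t$, the function $\nu$ decays rapidly and $\nu(t)=\int_t^\infty(\nu^2-E_x)\,ds$. If $|\nu(s)|\le\frac1{4s}$ for $s\ge t$, this formula gives $|\nu(t)|\le\frac3{16t}$. By continuity, $|\nu|\le\frac1{4t}$ for all $t>0$. Integrating the formula gives $\int_t^\infty|\nu|\le\frac14\int_t^\infty|\nu|+\fm$, so $|\log J|\le2\fm$. Also $|\dot J|\le e^{2\fm}\int\|E_x\|_\infty dt\le2\fm e^{2\fm}$. Finally, $\sg(t,\tau)=J(t)J(\tau)\int_\tau^tJ^{-2}ds$.
\end{proof}

\subsection{The density and the X-ray transform}
Time derivatives are handled with the scaling field $\Omega=t\pa_t-v\pa_v$.

\begin{lem}\label{Ldens}
If $\mathcal W$ is a nonempty word in $\pa_z,\pa_v,\Omega$, then $|\mathcal WX|\ls A^C\<t\>$. For $p>1$, the map $u\mapsto\chi\rho_E[u]$ is moderate from $S^p$ to $\cS_0$.
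\end{lem}

\begin{proof}
We have $\pa_t^2\Omega=(\Omega+2)\pa_t^2$. Hence $\mathcal WX$ solves the Jacobi equation with a source that is a sum of terms
\begin{equation}\label{source}
\big((t\pa_t)^i\pa_x^lE\big)(t,X)\prod_{r=1}^l\mathcal W_rX ,
\end{equation}
where the $\mathcal W_r$ are shorter nonempty words. Its Cauchy data at $t=0$ are those of $\mathcal W(z+vt)$, which are bounded. Induction and Lemma \ref{Ljac} give the first claim.

Substituting $v=v'/t$ in \eqref{dens} and differentiating gives
\begin{equation}\label{timeder}
(t\pa_t)^j\widehat{\rho_E[u]}(t,k)=\frac1{2\pi}\iint(\Omega-1)^j\big(ue^{-ikX}\big)\,dz\,dv .
\end{equation}
Since $\pa_vX=\sg(t,0)\simeq t$, we may integrate by parts $n$ times in $v$. For $t\ge\frac12$, this bounds \eqref{timeder} by $A^C|kt|^{j-n}$ times a seminorm of $u$.
\end{proof}

For $\psi\in\cS_0$, define $\cI\psi(z,v)=\int_0^\infty\psi(t,X(t))\,dt$. By Fubini's theorem,
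\begin{equation}\label{dual}
\iint\rho_E[u]\,\psi\,dx\,dt=\iint u\,\cI\psi\,dz\,dv .
\end{equation}

\begin{lem}\label{Lxray}
For each integer $p\ge2$ there are moderate functionals $c_j$ such that
\[
\psi\mapsto\cI\psi-\sum_{j=2}^{p-1}c_j(\psi)(1-\chi_0(v))v^{-j}
\]
is moderate from $\cS_0$ to $S^p$. The map $\Sigma_E$ is an area-preserving diffeomorphism, and $\Sigma_E^{\pm1}-{\rm id}$ is moderate in $S^2$. Consequently $u\mapsto u\circ\Sigma_E^{\pm1}$ is moderate on $S^p$, and $u\circ\Sigma_E^{-1}-u\in S^{p+2}$ for $u\in S^p$.
\end{lem}

\begin{proof}
We have $v\pa_v\cI\psi=-\int(\Omega+1)[\psi(t,X)]\,dt$. So $\cI$ is moderate into $S^0$ by Lemma \ref{Ldens}.

For $|v|\ge2$, put $\cI_j\psi=\int\psi(t,X)V^{-j}dt$, where $\psi$ may now have a nonzero spatial mean $\psi_0(t)$. Let $\Psi$ be the mean-zero primitive in $x$ of $\psi-\psi_0$, and let $\Psi_0(t)=\int_t^\infty\psi_0$. Differentiating $\Psi(t,X)V^{-j-1}$ and $\Psi_0V^{-j}$ in time gives
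\begin{equation}\label{fast}
\cI_j\psi=\Psi_0(0)v^{-j}-\cI_{j+1}(\pa_t\Psi+j\Psi_0E)+(j+1)\cI_{j+2}(\Psi E).
\end{equation}
Iterating, we expand $\cI\psi$ in powers of $v^{-1}$ with a remainder $O(A^C|v|^{-2p})$. The powers $v^0$ and $v^{-1}$ are absent when $\psi_0=0$. Interpolation with the $S^0$ bound, on rescaled dyadic intervals in $v$, shows that the remainder is moderate in $S^p$.

Next, $\Sigma_E-{\rm id}=(-\cI(tE),\cI E)$ and $\det D\Sigma_E=1$. The lift of $\Sigma_E$ to $\R^2$ is a proper local diffeomorphism, hence a diffeomorphism. The remaining claims follow from Cramer's rule and the chain rule.
\end{proof}

\section{Recovery of the datum from its density}

We construct a right inverse of $u\mapsto\rho_E[u]$ in the range of $\cI$. The first lemma shows that $\rho_E\cI$ is elliptic, and the second that it is injective.

\subsection{The normal operator}

\begin{lem}\label{Lnormal}
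For $\psi\in\cS_0$ and $t\ge0$, we have $\rho_E[\cI\psi]=2\pi|D_x|^{-1}\psi+K\psi$, where
\[
\widehat{K\psi}(t,k)=\sum_{l\ne0}\int_0^\infty|t-\tau|\,\beta_{kl}(t,\tau)\hat\psi(\tau,l)\,d\tau .
\]
The kernel satisfies $|\pa_{t,\tau}^\alpha\beta_{kl}|\ls A^C(|k|+|l|+t+\tau)^{-n}$ for all $\alpha$ and $n$.
\end{lem}

\begin{proof}
\emph{Step 1: two-point characteristics.}
Put $\sigma=t-\tau$ and $\Lambda=A(1+t+\tau)$. By \eqref{green}, any $x,y\in\R$ are joined by a unique solution of
\[
Y''(\theta)=\sigma^2E(\tau+\theta\sigma,Y(\theta)),\qquad Y(0)=y,\quad Y(1)=x .
\]
For $\tau<t$, the Dirichlet Green function of the Jacobi equation on $[\tau,t]$ is
\[
-\frac{\sg(\min(s,s'),\tau)\,\sg(t,\max(s,s'))}{\sg(t,\tau)}=O\big(\min(s,s')-\tau\big),
\]
and the case $t<\tau$ is symmetric. Therefore $Y$ is smooth in $(t,\tau,x,y)$, also across $\sigma=0$, and all its derivatives in these variables are $O(\Lambda^C)$. Define
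\[
\gamma(t,\tau,x,y)=\int_0^1(1-\theta)E(\tau+\theta\sigma,Y)\,d\theta,\qquad b=-\pa_x\gamma .
\]
We have $Y'(0)=x-y-\sigma^2\gamma$ and $\pa_xY'(0)=\sigma/\sg(t,\tau)$. Thus
\begin{equation}\label{jacobian}
\frac1{|\sg(t,\tau)|}=\frac1{|\sigma|}+|\sigma|\,b .
\end{equation}

\emph{Step 2: bounds for $b$.}
Let $\phi$ be the mean-zero primitive in $x$ of $E$. For $|x-y|\geq\Lambda^C$, we have $Y'=x-y+O(\sigma^2\|E\|_\infty)$. Write $E=(\frac d{d\theta}\phi-\sigma\phi_t)/Y'$ and integrate by parts. Repeat this once, using that $\phi$ and $\phi_t$ have zero mean. The result is
\[
\gamma=-\frac{\phi(\tau,y)}{x-y}+O\big(\Lambda^C|x-y|^{-2}\big),\qquad|x-y|\ge1 .
\]
By interpolation, every derivative of $b$ satisfies
\begin{equation}\label{b1}
|\pa^\alpha b|\ls\Lambda^{C}\<x-y\>^{-3/2}.
\end{equation}
Suppose now that $t\ge\max(\tau,1)$, and let $s=\tau+\theta\sigma$. Then $\pa_xY=\sg(s,\tau)/\sg(t,\tau)=O(s/t)$ and $\pa_yY=O(1)$. Induction, using the Green function and the decay of $E$, gives $|\pa_x^i\pa_y^jY|\ls A^C\<s\>t^{-i}$ for $i+j\ge1$. Hence $|\pa_x^nb|\ls A^Ct^{-n}$. In the same way, $|\pa_y^nb|\ls A^C\tau^{-n}$ when $\tau\ge\max(t,1)$.

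The function $b$ is invariant under $(x,y)\mapsto(x+2\pi,y+2\pi)$. Set
\[
\beta_{kl}=\frac1{2\pi}\int_\T\int_\R b\,e^{ily-ikx}\,dy\,dx .
\]
By \eqref{b1}, $|\pa^\alpha\beta_{kl}|\ls\Lambda^C(|k|+|l|)^{-n}$. For $t\ge\max(\tau,1)$, insert the cutoff $\chi_0((x-y)/t^M)$. The outer part is $O(\Lambda^{C_0}t^{-M/2})$, with $C_0$ independent of $M$. The inner part is $O(A^Ct^{M-n})$ after $n$ integrations by parts in $x$. So $\beta_{kl}$ decays faster than any power of $t$. For $\tau\ge t$, integrate by parts in $y$ instead. Interpolation gives the stated kernel bounds.

\emph{Step 3: the formula.}
Fix $(t,x)$. Let $X(\tau;v)$ be the characteristic through $(x,v)$ at time $t$, and write $\psi=\pa_x\Psi$. Substituting $y=X(\tau;v)$ and using \eqref{jacobian}, we find
\[
\int_{-R}^R\int\psi(\tau,X(\tau;v))\,d\tau\,dv
=\int\frac{\Psi(\tau,X(\tau;R))-\Psi(\tau,X(\tau;-R))}{\tau-t}\,d\tau+\iint|\sigma|\,b\,\psi\,dy\,d\tau+o(1)
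\]
as $R\to\infty$. The difference $X(\tau;\pm R)-x\mp R(\tau-t)$ is $O(|\tau-t|)$. It tends to zero as $R\to\infty$, by the integration by parts behind \eqref{fast}. By dominated convergence, we may replace $X(\tau;\pm R)$ by $x\pm R(\tau-t)$. The first integral becomes
\[
\sum_{l\neq0}e^{ilx}\int\hat\psi(\tau,l)\,\frac{2\sin(lR(\tau-t))}{l(\tau-t)}\,d\tau ,
\]
which tends to $2\pi|D_x|^{-1}\psi(t,x)$.
\end{proof}

\subsection{An energy estimate}

\begin{lem}\label{Lstab}
For $\psi\in\cS_0$, we have $\|\psi\|_0^2\ls A^C\|\cI\psi\|_{H^1}\|\psi\|_2$.
\end{lem}

\begin{proof}
Let $\cX=\pa_t+v\pa_x+E\pa_v$. Let $U(t,x,v)$ be the integral of $\psi$ over $[t,\infty)$ along the characteristic through $(t,x,v)$. Then $\cX U=-\psi$ and $U(0)=\cI\psi$. For fixed $A$, one integration by parts as in \eqref{fast} gives $U=O(\<v\>^{-1}\<t\>^{-n})$. By interpolation, $U_x$ and $U_v$ are $O(\<v\>^{-3/4}\<t\>^{-n})$.

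Regard $\nu$ and $J$ from Lemma \ref{Ljac} as functions of $(t,x,v)$. We have
\[
\cX U_v=-U_x,\qquad\cX U_x=-\psi_x-E_xU_v,\qquad\cX\nu=E_x-\nu^2 .
\]
Therefore
\[
\cX\big(U_xU_v+\nu U_v^2\big)=-\psi_xU_v-(U_x+\nu U_v)^2 .
\]
Multiply by $\chi_0(v/R)$, integrate over $t\ge0$ and $(x,v)$, and let $R\to\infty$. The term $\psi_xU_v$ is a $v$-derivative and disappears. We obtain
\[
\|U_x+\nu U_v\|_{L^2_{t,x,v}}\ls\|\cI\psi\|_{H^1}.
\]
Since $\cX(U_v/J)=-(U_x+\nu U_v)/J$, it follows that $\|U_v(t)\|_{L^2}\ls\<t\>^{1/2}\|\cI\psi\|_{H^1}$. Thus $\<t\>^{-2}U_v$ and $\<t\>^{-2}U_x$ are bounded in $L^2_{t,x,v}$ by $C\|\cI\psi\|_{H^1}$. Finally, test the equation $\psi_x=-\cX U_x-E_xU_v$ against $\chi_0(v)\psi_x$ and move $\cX$ onto the test function.
\end{proof}

\subsection{Output of the linear analysis}

\begin{prop}\label{Psolve}
For each integer $p\ge2$ there are moderate linear maps $\cT:\cS_0\to S^p$ such that $\rho_E[\cT r]=r$ for $t\ge1$.
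\end{prop}

\begin{proof}
\emph{Step 1: inversion of the normal operator.}
On mean-zero functions in $L^2(\R\times\T)$, put
\[
\cM=1+\frac1{2\pi}\chi|D_x|^{1/2}K|D_x|^{1/2}\chi .
\]
By Lemma \ref{Lnormal} and the identity $\pa_t^2|t-\tau|=2\delta(t-\tau)$, we have $\|(\cM-1)\psi\|_{n+1}\ls A^C\|\psi\|_n$ for all $n\ge0$. So $\cM-1$ is compact, and
\begin{equation}\label{ell}
\|\psi\|_n\ls A^C\big(\|\cM\psi\|_n+\|\psi\|_0\big).
\end{equation}
In particular, $\cM\psi\in\cS_0$ implies $\psi\in\cS_0$. For such $\psi$, put $\varphi=|D_x|^{1/2}\chi\psi$. By \eqref{dual},
\[
\<\cM\psi,\psi\>=\|(1-\chi^2)^{1/2}\psi\|_{L^2}^2+\frac1{2\pi}\|\cI\varphi\|_{L^2}^2 .
\]
Apply Lemma \ref{Lstab} to $\varphi$. Use $\|\cI\varphi\|_{H^1}^2\ls\|\cI\varphi\|_{L^2}\|\cI\varphi\|_{H^2}$ and Lemma \ref{Lxray}. For some fixed $n$, this gives
\[
\|\psi\|_0^2\ls A^C\<\cM\psi,\psi\>^{1/4}\|\psi\|_n^{3/2}\ls A^C\|\cM\psi\|_0^{1/4}\|\psi\|_n^{7/4}.
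\]
With \eqref{ell}, we get $\|\psi\|_0\ls A^C\|\cM\psi\|_n$. By the Fredholm alternative $\cM$ is invertible, and $\cM^{-1}$ is moderate on $\cS_0$. The map
\[
\cT_0=\frac1{2\pi}\,\cI\,|D_x|^{1/2}\chi\,\cM^{-1}|D_x|^{1/2}
\]
satisfies $\rho_E[\cT_0r]=r$ for $t\ge1$.

\emph{Step 2: decay in velocity.}
For $2\le j<p$, let $b_j=(1-\chi_0(v/R))v^{-j}$, where $R=C_1A^{C_1}$. By Lemma \ref{Lxray}, there are moderate functionals $d_j$, independent of $R$, such that $\cT_1r=\cT_0r-\sum_jd_j(r)b_j$ is moderate into $S^p$. For $t\ge1$,
\[
\rho_E[\cT_1r]=r-\sum_jd_j(r)r_j,\qquad r_j=\chi\rho_E[b_j].
\]
The seminorms of $b_j$ in $S^{3/2}$ are $O(R^{-1/2})$. Lemma \ref{Ldens} gives $|d_i(r_j)|\ls A^CR^{-1/2}$, which is at most $1/(2p)$ when $C_1$ is large. Hence $1-\sum_jd_j(\cdot)r_j$ has a moderate inverse on $\cS_0$. Compose $\cT_1$ with this inverse.
\end{proof}

\section{Linearized dynamics around a M\"obius kick}

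Fix $F\in S^p$ satisfying \eqref{ND}, and $\kappa$ as in Proposition \ref{P1}. This section treats the model that appears as $A\to\infty$, with time $s=t/A$ and fast phase $w=Av$. We work on the torus of $(z,w)$, with normalized inner product $\<\cdot,\cdot\>$, and treat $v$ as a parameter. Put $y=z+w$ and $\zeta=e^{iy}$. The derivative $\pa_y$ is taken at fixed $z$, and $a'=\pa_ya$. Note that
\[
1+a'=\frac{1-\kappa^2}{|1+\kappa\zeta|^2}>0 .
\]

\subsection{The response operator}
The characteristics of the model, and their Green function, are
\[
\mathbf X(s)=z+sw+(s-1)_+a(y),\qquad\mathbf G(s,s')=(s-s')_++(s-1)_+(1-s')_+\,a'(y).
\]
With $\{f,h\}=f_zh_w-f_wh_z$, one checks that $\mathbf G(s,s')=\{\mathbf X(s'),\mathbf X(s)\}$ for $s'<s$. For integers $k,m$ with $km>0$, put $\se_{km}=e^{ik\mathbf X(m/k)}$. By \eqref{mob}, for $k,m\ge1$,
\begin{equation}\label{basis}
\se_{km}=e^{inz}\zeta^jB^{n_-},\qquad n=k-m,\quad j=\min(k,m),\quad n_-=\max(-n,0).
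\end{equation}
Let $\HH$ be the Hardy space in $\zeta$. The functions \eqref{basis} form an orthonormal basis of
\[
\cH=\bigoplus_{n\in\Z}e^{inz}\zeta B^{n_-}\HH .
\]
We denote by $\Pi$ the orthogonal projection onto $\cH$.

Let $\cP$ be the Fr\'echet space of families $H=(H_{km}(v))_{km>0}$ that are Schwartz in $v$, decrease rapidly in $(k,m)$, and satisfy $H_{-k,-m}=\overline{H_{km}}$. The entry $H_{km}$ is the amplitude of a kick of mode $k$ at time $m/k$. The resulting first-order displacement and density response are
\begin{equation}\label{defL}
\mathbf Y_H(s)=\sum_{km>0}\mathbf G\Big(s,\frac mk\Big)H_{km}\se_{km},\qquad
(\cL H)_{km}=\frac{2\pi}{|k|}\Big\<-ikF\,\mathbf Y_H\Big(\frac mk\Big),\se_{km}\Big\>.
\end{equation}

\begin{lem}\label{Lresp}
For $k,m\ge1$, we have $\<F,\se_{km}\>=0$ and
\[
(\cL H)_{km}=\frac{2\pi}k\big\<\overline G\,\pa_y\Theta,\se_{km}\big\>,\qquad\text{where}\quad\Theta=\sum_{k',m'\ge1}\frac{H_{k'm'}}{ik'}\se_{k'm'} .
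\]
\end{lem}

\begin{proof}
The function $F$ does not depend on $y$, while $\zeta^jB^{n_-}$ has mean zero. This is the first claim.

Write $\se=\se_{km}$, $\se'=\se_{k'm'}$, $s=m/k$ and $s'=m'/k'$. For $s'<s$, we have $-ik\,\mathbf G\,\se'\,\overline\se=\{\se',\overline\se\}/(ik')$. Integrating by parts,
\[
(\cL H)_{km}=\frac{2\pi}k\sum_{s'<s}\frac{H_{k'm'}}{ik'}\big\<(G+\overline G)\,\pa_y\se',\se\big\>.
\]
Terms with $k'<0$ vanish, because $\pa_y\se'$ and $\overline\se$ then contain only negative powers of $\zeta$.

Let $k'>0$, let $(n',j')$ be as in \eqref{basis}, and suppose that $\<e^{ilz}\pa_y\se',\se\>\ne0$ with $l\ne0$. Then $l=n-n'$. It suffices to show that $s'<s$ if and only if $l<0$. Note that $s=j/(j+n)\le1$ for $n\ge0$, and $s=1+|n|/j$ for $n<0$.
\begin{itemize}
\item If $n,n'\ge0$, then $j=j'$, and the claim follows.
\item If exactly one of $n,n'$ is negative, then exactly one of $s,s'$ exceeds $1$, and the claim follows.
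\item If $n,n'<0$, then $l=|n'|-|n|$. The inner product is the mean of
\[
\zeta^{j'-j}\Big(ij'B^l+\frac{|n'|}l\pa_yB^l\Big).
\]
For $l<0$, the bracket contains only nonpositive powers of $\zeta$. Hence $j'\ge j$, and $s'<s$. For $l>0$, it contains only nonnegative powers. Hence $j'\le j$, and $s'>s$.\qedhere
\end{itemize}
\end{proof}

\subsection{Surjectivity}
We use Malgrange's division theorem \cite[Theorem 7.5.6]{Hor} in the following form. Let $h(z,\lambda)$ be smooth and complex-valued near $(z_0,\lambda_0)\in\R\times\R^d$, with $h=0$ and $\pa_zh\ne0$ at that point. Then every smooth $R$ can be written near $(z_0,\lambda_0)$ as $R=Qh+\ell(\lambda)$, with $Q$ and $\ell$ smooth.

\begin{prop}\label{Ponto}
The map $\cL:\cP\to\cP$ is continuous and onto. Every bounded subset of $\cP$ is contained in the image of a bounded set.
\end{prop}

\begin{proof}
By \eqref{basis}, the map $H\mapsto\sum_{k,m\ge1}H_{km}\se_{km}$ identifies $\cP$ with the Schwartz functions of $(z,y,v)$ that lie in $\cH$ for each $v$. Moreover, $\Pi$ preserves the Schwartz class. Continuity follows from Lemma \ref{Lresp}. Given such a function $R$, we must solve $\Pi(\overline G\pa_y\Theta)=R$.

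\emph{Step 1: division by $\overline G$.}
Put $\varepsilon=\sqrt{1-\kappa^2}\,\zeta/(1+\kappa\zeta)$ and $\theta=y+a(y)-z$. Then $|\varepsilon|^2=1+a'$, and the functions $\varepsilon B^j$ with $j\ge n$ form an orthonormal basis of $\zeta B^n\HH$. Consequently the functions $\varepsilon e^{i(j\theta+nz)}$, $(j,n)\in\Z^2$, form an orthonormal basis of $L^2(\T^2)$. Those with $j,n\ge0$ span $\cH$.

Write $R=\varepsilon\widetilde R(z,\theta,v)$. We claim that there are Schwartz functions $Q$ and $s_l$ with
\begin{equation}\label{div}
\widetilde R=\overline G\,Q+\sum_{l=1}^Ls_l(\theta,v)e^{-ilz}.
\end{equation}
For large $|v|$, take $Q=\widetilde R/\overline G$, which is Schwartz by \eqref{ND}. By a partition of unity in $(\theta,v)$, it remains to work near a point $(\theta_0,v_0)$. By \eqref{ND}, $G(\cdot,v_0)$ has finitely many zeros $z_1,\dots,z_L$, all simple. Near each $z_i$, divide $\widetilde R$ and the functions $e^{-ilz}$ by $\overline G$. Call the remainders $\ell_i(\theta,v)$ and $\ell_{il}(\theta,v)$. At $(\theta_0,v_0)$, the matrix $(\ell_{il})=(e^{-ilz_i})$ is an invertible Vandermonde matrix. So we can solve $\sum_l\ell_{il}s_l=\ell_i$ nearby. Then $\widetilde R-\sum_ls_le^{-ilz}$ is a smooth multiple of $\overline G$, which proves \eqref{div}.

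The sum in \eqref{div}, multiplied by $\varepsilon$, is orthogonal to $\cH$. Hence $U=\varepsilon Q$ satisfies $\Pi(\overline GU)=R$.

\emph{Step 2: inversion of $\pa_y$.}
Write $\Theta=\sum_ne^{inz}B^{n_-}\Theta_n$, with $\Theta_n\in\zeta\HH$. Let $P_+$ be the projection onto $\zeta\HH$. On the $n$-th component, $-i\Pi\pa_y$ acts as
\[
T_n=-i\pa_y+n_-P_+(1+a')P_+ .
\]
This operator is self-adjoint and $T_n\ge1$, so it is invertible. We have
\[
\|h\|_{H^{j+1}}\ls\|T_nh\|_{H^j}+\<n\>\|h\|_{H^j}.
\]
Thus $T_n^{-1}$ is bounded on every $H^j$, with a norm polynomial in $n$. Differentiating in $v$ gives the same conclusion for its $v$-derivatives. So $\Pi\pa_y\Theta=\Pi U$ has a Schwartz solution $\Theta\in\cH$.

The space $\cH$ is invariant under multiplication by $e^{iz}$. Hence $\cH^\perp$ is invariant under $\overline G$, that is, $\Pi\overline G=\Pi\overline G\Pi$. It follows that $\Pi(\overline G\pa_y\Theta)=\Pi(\overline GU)=R$.

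\emph{Step 3: bounded sets.}
A bounded subset of $\cP$ is relatively compact. It therefore lies in the closed convex hull of a null sequence. By the open mapping theorem, this sequence lifts to a null sequence, whose closed convex hull is compact.
\end{proof}

\section{Nonlinear closure of a single cascade}

We now prove Proposition \ref{P1}. Suppose that $E=0$ for $t\ge T$, where $T\geq1$. Throughout, $A$ is large and $s=t/A$.

\subsection{Pulse trains and the residual}
For $H\in\cP$, put
\[
h_{km}(\xi)=\frac1{2\pi}\int H_{km}(v)e^{-iv\xi}dv,\qquad\cE[H](t,x)=\sum_{km>0}|k|\,h_{km}(kt-mA)\,e^{ikx}.
\]
Let $d$ be the distance from $|k|t$ to $\{A,2A,3A,\dots\}$, and let $W=\<k\>\<s\>\<d\>$. We measure real mean-zero functions in the norms
\[
\|r\|_{\cC,n}=\max_{j\le n}\sup_{t,k}W^n|\pa_t^j\hat r(t,k)| .
\]
``Bounded in $\cC$'' means that each of these norms is bounded uniformly in $A$.

The map $\cE$ sends bounded families in $\cP$ to bounded families in $\cC$. Conversely, a bounded family in $\cC$ equals $\cE[R]$ for a bounded family $R$ in $\cP$. To see this, split $\hat r(t,k)$, for $k\ge1$, by a partition of unity in the variable $kt/A$. Take the $m$-th piece supported in $|kt/A-m|\le\frac23$ for $m\ge2$, and the first piece in $kt/A\le\frac53$.

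The weight $W$ changes by a bounded factor on time intervals of length $1/|k|$. Interpolation therefore gives
\begin{equation}\label{intC}
r\text{ bounded in }\cC,\quad|\hat r|\ls A^{-\gamma}W^C\quad\Longrightarrow\quad r=O(A^{-\gamma'})\text{ in }\cC\ \text{ for all }\gamma'<\gamma .
\end{equation}

Define
\[
e=A^{-1}\omega(t)\cE[H],\qquad\omega(t)=\chi(t/A^{1/2})\big(1-\chi(t/A^2)\big).
\]
Where $\omega\ne1$, we have $W\gtrsim A^{1/4}$. So the cutoff changes each pulse only negligibly. Let $H^0_{kk}=(-\kappa)^{|k|}/(ik)$, and let $H^0_{km}=0$ for $m\neq k$. We consider families with
\begin{equation}\label{close}
H-H^0=O(\delta)\ \text{ in }\cP,\qquad A^{-1}\le\delta=\delta(A)\to0 .
\end{equation}
Then
\begin{equation}\label{hille}
\fm(e)\le2\sum_{k\ge1}\|\kappa\|_{\mathcal A}^k+o(1)\le\frac2{19}+o(1),\qquad\int\|e_x\|_\infty dt=O(A^{-1}).
\end{equation}
Treating $t\le T$ and $t\ge T$ separately, we see that $\fh(E+e)<\frac18$. Both $e$ and $E+e$ are regular families of fields.

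For $t\ge T$, we have $\rho_{E+e}[u]=\rho_e[F]$. Define the residual
\[
r[H]=\mathbf 1_{t\ge T}\big(\rho_e[F]-\pa_xe\big).
\]
It vanishes for $t\le\frac12A^{1/2}$, because $(u,E)$ is exact. It equals $\rho_{E+e}[u]-\pa_x(E+e)$ for $t\ge1$.

The characteristics of $e$ have the form $X=z+vt+\Delta(t;z,Av,v)$. Here $\Delta(t;z,w,v)$ is periodic in $(z,w)$, has zero Cauchy data at $t=0$, and solves
\begin{equation}\label{Delta}
\pa_t^2\Delta=\frac{\omega(t)}A\sum_{km>0}|k|\,h_{km}(\xi)e^{iv\xi}\,e^{i(kz+mw+k\Delta)},\qquad\xi=kt-mA .
\end{equation}
Every $(z,w,v,\Delta)$-derivative of the right side is dominated by a function of $t$ whose integral against $\<s\>^n$ is $O(A^{-1})$, for all $n$. Gronwall's lemma and induction give
\begin{equation}\label{Dbound}
|\pa_{z,w,v}^\alpha\Delta|\ls s,\qquad|\pa_t\Delta|\ls A^{-1}.
\end{equation}
We will also use the following identity. For smooth $Q(z,w,v)$, let $Q_m(v)$ be the mean of $Qe^{-imw}$ over $(z,w)$. Then
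\begin{equation}\label{twoscale}
\frac1{2\pi}\iint Q(z,Av,v)e^{-ikvt}\,dz\,dv=\sum_{m\in\Z}\int Q_m(v)e^{-iv(kt-mA)}\,dv .
\end{equation}

\begin{lem}\label{Lclass}
Under \eqref{close}, the family $r[H]$ is bounded in $\cC$.
\end{lem}

\begin{proof}
It suffices to bound $\rho=\rho_e[F]$ for $t\ge\frac12A^{1/2}$. We use \eqref{dens}.

By \eqref{green} and \eqref{Dbound}, $\pa_vX\simeq t$ and $|\pa_v^jX|\ls A^{j-1}t$. Integration by parts in $v$ gives $|\hat\rho|\ls(|k|s)^{-n}$. For $t\le A$, we have $\int_0^t(t-\tau)\|e_x\|_\infty d\tau=O(\delta)$, so $\pa_zX=1+O(\delta)$. Integration by parts in $z$ then gives $|\hat\rho|\ls|k|^{-n}$. Together,
\[
|\hat\rho|\ls(\<k\>\<s\>)^{-n}.
\]

Next apply \eqref{twoscale} to $Q=Fe^{-ik(z+\Delta)}$. By \eqref{Dbound},
\[
|\hat\rho|\ls(\<k\>\<s\>)^{n+2}\<{\rm dist}(kt,A\Z)\>^{-n}.
\]
Since $|k|t\ge\frac12A^{1/2}$ and $d\le A$, we have $\<{\rm dist}(kt,A\Z)\>\gtrsim\<d\>^{1/2}$. Hence $|\hat\rho|\ls W^{-n}$ for all $n$.

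Finally, we claim that $|\Omega^jX|\ls t^j$ for $j\geq1$. By induction, the source \eqref{source} at time $\tau$ is bounded by $\tau^j\mathsf m(\tau)$, where
\[
\mathsf m=\sum_{i,l\le j}\|\pa_t^i\pa_x^le\|_\infty,\qquad\int\tau\,\mathsf m(\tau)\,d\tau\ls1 .
\]
The claim follows from \eqref{green}. Since $F\in S^p$, formula \eqref{timeder} gives $|\pa_t^j\hat\rho|\ls|k|^j$. Interpolation completes the proof.
\end{proof}

\subsection{Comparison with the kicked model}

\begin{lem}\label{Lcomp}
Assume \eqref{close}, and let $\widetilde H$ be bounded in $\cP$. Let $r'$ be the derivative of $r[H]$ in the direction $\widetilde H$. Then
\[
|\widehat{r[H]}|\ls\delta W^C,\qquad\big|\widehat{r'}-\widehat{\cE[\cL\widetilde H]}\big|\ls\delta W^C .
\]
Moreover, with $y=z+Av$,
\begin{equation}\label{scat}
\Sigma_e(z,v)=\big(z-a(y,v)+O(\delta),\ v+A^{-1}a(y,v)+O(\delta/A)\big).
\end{equation}
\end{lem}

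\begin{proof}
\emph{Step 1: characteristics.}
Integrate \eqref{Delta}, written in the time variable $\tau$, against $(t-\tau)_+$. In the term $(k,m)$, freeze $(t-\tau)_+/A$ and $\Delta(\tau)$ at $\tau=mA/k$. Both functions are Lipschitz with constant $O(A^{-1})$. Also $\int|k|h_{km}(\xi)e^{iv\xi}d\tau=H_{km}(v)$. The errors sum to $O(\<s\>/A)$. By \eqref{close},
\[
\Delta(t)=(s-1)_+\,a(y+\Delta(A),v)+O(\delta\<s\>),\qquad y=z+w .
\]
Taking $t=A$ gives $\Delta(A)=O(\delta)$. Hence
\begin{equation}\label{c1}
z+sw+\Delta(t)=\mathbf X(s)+O(\delta\<s\>).
\end{equation}
Integrating \eqref{Delta} against $1$ and against $\tau$ in the same way proves \eqref{scat}.

Let $\Delta'$ be the derivative of $\Delta$ in the direction $\widetilde H$. Gronwall's lemma gives $|\pa_t\Delta'|\ls A^{-1}$. We freeze the linearized equation as before and use \eqref{c1}:
\[
\Delta'(t)=(s-1)_+\,a'(y)\,\Delta'(A)+\sum_{km>0}\Big(s-\frac mk\Big)_+\widetilde H_{km}\se_{km}+O(\delta\<s\>).
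\]
Evaluating at $t=A$ and substituting back yields
\begin{equation}\label{c2}
\Delta'(t)=\mathbf Y_{\widetilde H}(s)+O(\delta\<s\>).
\end{equation}

\emph{Step 2: densities.}
The term $\pa_xe$ and its variation are $O(A^{-1})$ in $\cC$. For $t\le\frac12A^{1/2}$, both $r[H]$ and $r'$ vanish, and $\cE[\cL\widetilde H]$ is negligible. So let $t\ge\frac12A^{1/2}$ and $k\ge1$.

By \eqref{c1} and \eqref{c2}, up to errors $O(\delta W^C)$, the density and its variation are given by \eqref{twoscale} with
\[
Q(s)=Fe^{-ik(z+(s-1)_+a)}\qquad\text{and}\qquad Q(s)=-ik\,\mathbf Y_{\widetilde H}(s)\,Fe^{-ik(z+(s-1)_+a)},
\]
respectively. These functions and their $(w,v)$-derivatives are bounded by $W^C\<v\>^{-p}$. They are locally Lipschitz in $s$ with the same bound.

Let $m$ be a positive integer nearest to $kt/A$. All other terms of \eqref{twoscale} have $|\xi|\ge\frac12A^{1/2}$. After two integrations by parts, their sum is $O(A^{-1}W^C)$. The other terms of $\cE[\cL\widetilde H]$ are negligible. In the remaining term, replace $s$ by $m/k$. Since $|s-m/k|\le|\xi|/A$, one integration by parts bounds the error by $O(A^{-1}W^C)$.

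At $s=m/k$, the first amplitude has $Q_m=\<F,\se_{km}\>$, which vanishes by Lemma \ref{Lresp}. The second has $Q_m=\frac k{2\pi}(\cL\widetilde H)_{km}$, by \eqref{defL}.
\end{proof}

\subsection{Completion of the single-cascade construction}

\begin{proof}[Proof of Proposition \ref{P1}]
\emph{Step 1: corrections to all orders.}
Put $\gamma_n=\frac12+\frac n4$. We construct families $H^n$ with
\[
H^n-H^0=O(A^{-1/2})\ \text{ in }\cP,\qquad r[H^n]=O(A^{-\gamma_n})\ \text{ in }\cC .
\]
For $n=0$, use Lemmas \ref{Lclass} and \ref{Lcomp} with $\delta=A^{-1}$, together with \eqref{intC}.

Given $H^n$, write $r[H^n]=A^{-\gamma_n}\cE[R]$ with $R$ bounded. Proposition \ref{Ponto} gives a bounded $\widetilde H$ with $\cL\widetilde H=-R$. Set $H^{n+1}=H^n+A^{-\gamma_n}\widetilde H$. Apply Lemma \ref{Lcomp}, with $\delta=A^{-1/2}$, along the segment from $H^n$ to $H^{n+1}$. This gives
\[
|\widehat{r[H^{n+1}]}|\ls A^{-\gamma_n-1/2}W^C .
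\]
Lemma \ref{Lclass} and \eqref{intC} close the induction.

Choose $A_n\uparrow\infty$ such that, for $A\ge A_n$, the first $n$ seminorms of $H^n-H^0$ are at most $A^{-1/4}$, and $\|r[H^n]\|_{\cC,n}\le A^{-n/4}$. Set $H=H^n$ for $A_n\le A<A_{n+1}$. Then \eqref{close} holds with $\delta=A^{-1/4}$, and $r[H]$ is negligible in $\cS_0$. Let $e^A=e$ be the corresponding field. Formula \eqref{pulse} follows from $H^0_{11}=i\kappa$.

\emph{Step 2: the exact pair.}
Apply Proposition \ref{Psolve} to the family $E+e$, and set $u^A=u-\cT r[H]$. The pair $(u^A,E+e)$ is exact, and $u^A-u$ is negligible in $S^p$. In particular, $u^A\ge\frac c2\<v\>^{-p}$.

\emph{Step 3: the new profile.}
By Lemma \ref{Lxray}, $F^A-F\circ\Sigma_e^{-1}$ is negligible in $S^p$. Let $(z',v')=\Sigma_e(z,v)$. By \eqref{scat}, $z'+Av'=z+Av+O(\delta)$. Hence
\[
z=z'+a(z'+Av',v')+O(\delta),\qquad v=v'+O(A^{-1}).
\]
This proves \eqref{newprofile} for $j=0$. The characteristic solves
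\[
X(t)=z'+v't+\int_t^\infty(\tau-t)\,e(\tau,X)\,d\tau ,
\]
and $\int\tau\|\pa_x^le\|_\infty d\tau\ls1$ for all $l$. So all $z'$-derivatives of $(z,v)$ are bounded uniformly in $A$. Interpolation in $z'$ gives \eqref{newprofile} for all $j$.

It remains to check \eqref{ND}. Write $F=F_0+2\,{\rm Re}\,F_+(e^{iz},v)$, where $F_+(\zeta,v)=\sum_{l\ge1}F_l(v)\zeta^l$. Then
\begin{equation}\label{compose}
F(z+a(z+Av,v),v)=F_0(v)+2\,{\rm Re}\,F_+(M_v(e^{iz}),v),\qquad M_v(\zeta)=e^{-iAv}B(e^{iAv}\zeta).
\end{equation}
The map $M_v$ is an automorphism of the disc. So the function $G$ associated with \eqref{compose} is $(1+a')\,G(z+a,v)$. It satisfies \eqref{ND} with lower bounds independent of $A$. By \eqref{newprofile}, $F^A$ satisfies \eqref{ND} for large $A$.
\end{proof}

\section{Repeated cascades and generic strong relaxation}

\subsection{Admissible backgrounds and Schwartz data}
The first lemma passes from $\cD$ to admissible pairs. The second passes back to $\cD$.

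\begin{lem}\label{Lstart}
Every $\fin\in\cD$ is the datum of an exact pair $(u_*,E_*)$ with $u_*$ positive and Schwartz. There are admissible pairs $(u,E)$ with $E=E_*$ for $t\le1$ and with $u$ arbitrarily close to $u_*$ in $S^p$.
\end{lem}

\begin{proof}
\emph{Step 1: the pair $(u_*,E_*)$.}
Let $E$ be the field of $\fin$. Differentiating the representation \eqref{dens} $j$ times in $t$ involves powers of $V$ and the derivatives $\pa_t^i\pa_x^lE$ with $i\le j-2$. If the latter are bounded, then $|\pa_t^j\hat\rho|\ls\<k\>^j$. Interpolation with \eqref{defD} shows that $\pa_t^{j-1}\hat\rho$ decays rapidly in $(t,k)$. By induction, $E$ is Schwartz on $t\ge0$.

Put $E_*(t)=E(t-1)$ for $t\ge1$. Extend it smoothly with zero mean to $t<1$, and cut it off on a short interval to the left of $1$. Then $\fh(E_*)<\frac18$. Set $u_*=\fin\circ\Phi_1$.

Until Step 4 the field is $E_*$, and $\cT$ takes values in $S^{p+1}$. Write $Nh=h-\cT\chi\rho_{E_*}[h]$. Adding $Nh$ to the first entry of an exact pair preserves exactness.

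\emph{Step 2: large velocities.}
Let $h=\<v\>^{-p}(2+\cos z)$, and let $u_1=u_*+\eta Nh$ with $\eta>0$ small. Both $Nh-h$ and $(Nh)\circ\Sigma_{E_*}^{-1}-h$ belong to $S^{p+1}$. So $Nh\ge\frac12\<v\>^{-p}$ outside a compact set, and $u_*$ is bounded below on that set. Hence $u_1\ge c\<v\>^{-p}$. The function $G_1$ associated with $u_1$ satisfies $|G_1|\ge c\<v\>^{-p}$ for $|v|\ge R$, for some $R$.

\emph{Step 3: bounded velocities.}
For $\lambda\in\C^2$ and large $L$, put
\[
F^\lambda=2\,{\rm Re}\big[(\lambda_1e^{iz}+\lambda_2e^{2iz})\chi_0(v/R)e^{-iLv}\big],\qquad h^\lambda=F^\lambda\circ\Sigma_{E_*}.
\]
We claim that $\chi\rho_{E_*}[h^\lambda]$ is negligible with respect to $L$. It is moderate by Lemma \ref{Ldens}, so a bound on its Fourier coefficients suffices. Parametrize the characteristics by their scattering data $(z,v)$. Then $\pa_zX=J\simeq1$, and $X-z-vt$ is $O(\<t\>^{-n})$ with all its $(z,v)$-derivatives. Consider $\iint F^\lambda e^{-ikX}dz\,dv$.
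\begin{itemize}
\item If $|k|\ge L^{1/3}$, integrate by parts in $z$.
\item If $|k|\le L^{1/3}$ and $t\le L^{1/3}$, integrate by parts in $v$.
\item If $|k|\le L^{1/3}\le t$, replace $X$ by $z+vt$. The integral then involves the Fourier transform of $\chi_0(\cdot/R)$ at $\pm(L+|k|t)$.
\end{itemize}
In each case the result is $O(L^{-n})$, which proves the claim.

Thus the profile of $Nh^\lambda$ differs negligibly from $F^\lambda$. Let $\Gamma(z,v)\lambda\in\C^2$ be the value of $(G,\pa_zG)$ for this profile. The map $\Gamma(z,v)$ is real-linear. For $F^\lambda$ itself it is uniformly invertible on $\T\times[-R,R]$, so we can fix $L$ such that $\Gamma$ is invertible there.

The first condition in \eqref{ND} fails on this set for $u_2=u_1+Nh^\lambda$ only if $\lambda$ lies in the image of the smooth map $(z,v)\mapsto-\Gamma^{-1}(G_1,\pa_zG_1)$. That image has measure zero in $\C^2$. Choose a small $\lambda$ outside it. Then $u_2$ satisfies \eqref{ND} and the lower bound.

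\emph{Step 4: truncation in time.}
The fields $E^A=(1-\chi(t/A))E_*$ form a regular family. By Gronwall's lemma, their characteristics differ from those of $E_*$ by $O(A^{-n}t)$. Their scattering maps differ from $\Sigma_{E_*}$ by $O(A^{-n})$.

The residual $r=\rho_{E^A}[u_2]-\pa_xE^A$ vanishes on $[1,A/2]$; extend it by zero to $t\le1$. It is moderate, and $|\hat r|\ls A^{-n}|k|t$. So it is negligible. With $\cT$ now associated with $E^A$, the pair $(u_2-\cT r,E^A)$ is exact. By interpolation, its profile converges to that of $(u_2,E_*)$ with the weight $\<v\>^p$, together with all $z$-derivatives. It is therefore admissible for large $A$.
\end{proof}

\begin{lem}\label{Ltail}
Let $(u,E)$ be exact, with $u\in S^p$ and $u\ge c\<v\>^{-p}$. There are positive Schwartz functions $\tilde u$, arbitrarily close to $u$ in $S^{p-1}$, such that $(\tilde u,E)$ is exact.
\end{lem}

\begin{proof}
Let $\vartheta>0$ be smooth, equal to $1$ on $[-1,1]$ and to $|v|^{-1}$ for $|v|\ge2$. Put $u_R=\vartheta(v/R)u$. Then $u_R\in S^{p+1}$, and $u_R\ge c'\<v\>^{-p-1}$ uniformly in $R\ge1$. Moreover, $u_R\to u$ in $S^{p-1}$ as $R\to\infty$. Hence $\cT\chi\rho_E[u_R-u]\to0$ in $S^{p+1}$. For large $R$, the function
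\[
u'=u_R-\cT\chi\rho_E[u_R-u]
\]
satisfies the hypotheses with $p+1$ in place of $p$, and it is close to $u$ in $S^{p-1}$.

Iterate this step. Make the $n$-th change smaller than $2^{-n}\eta$ in the first $n_0+n$ seminorms of each of $S^{p-1},\dots,S^{p+n-2}$. Make it also smaller than $2^{-n}$ times the current function on $|v|\le n$. The limit is positive and belongs to every $S^q$, so it is Schwartz. It is exact by Lemma \ref{Ldens}. Since $\eta$ and $n_0$ are arbitrary, the lemma follows.
\end{proof}

\subsection{Exhausting the wave}
Put $\kappa_0=1/(20\|\chi_0\|_{\mathcal A})$ and $\kappa_R=\kappa_0\chi_0(v/R)$. These functions are allowed in Proposition \ref{P1}.

\begin{lem}\label{Lexhaust}
Let $(u,E)$ be admissible, let $n\ge1$, and let $I$ be a bounded open interval. For each property below there is an admissible pair $(u',E')$, with profile $F'$, that has this property. It can be chosen with $E'=E$ for $t\le1$ and with $u'$ arbitrarily close to $u$ in $S^p$.
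\begin{enumerate}[(a)]
\item $\|F'-F'_0\|_{L^2}^2<1/n$.
\item $|\int F'_0\varphi\,dv|>n\|\varphi\|_{H^{-1/n}(\R)}$ for some $\varphi\in C_c^\infty(I)$.
\item $(t-1)\|E'(t)\|_{L^2}>n$ for some $t$.
\end{enumerate}
\end{lem}

\begin{proof}
Property (c) follows from \eqref{pulse} with $\kappa=\kappa_R$ and $R$ large.

In \eqref{compose}, we have $M_v(0)=\kappa e^{-iAv}$. By the mean value property and \eqref{newprofile},
\begin{equation}\label{mean}
F^A_0=F_0+2\,{\rm Re}\sum_{l\ge1}\kappa^lF_l\,e^{-ilAv}+o(1)\quad\text{in }L^2(\R).
\end{equation}
By \eqref{ND}, there are $l\ge1$ and $\varphi_0\in C_c^\infty(I)$ with $\int F_l\varphi_0\ne0$. Take $\kappa=\kappa_R$ with $I\subset[-R,R]$, and put $\varphi=\varphi_0e^{ilAv}$. By the Riemann--Lebesgue lemma, $\int F^A_0\varphi\to\kappa_0^l\int F_l\varphi_0\neq0$, while $\|\varphi\|_{H^{-1/n}}\to0$. This proves (b).

For (a), let $\mathcal Q(F)=\sum_{l\ge1}l\int|F_l|^2dv$. Up to a constant, this is the Dirichlet integral of $F_+$ over the disc, integrated in $v$. It is unchanged by composition with $M_v$. Hence \eqref{newprofile} and \eqref{mean} give, as $A\to\infty$,
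\[
\mathcal Q(F^A)\to\mathcal Q(F),\qquad
\int|F_0^A|^2dv\to\int|F_0|^2dv+2\sum_{l\ge1}\int\kappa^{2l}|F_l|^2dv .
\]
Apply Proposition \ref{P1} repeatedly, with $\kappa=\kappa_j$ at step $j$. At each step take $A$ so large that the errors in both limits are below $2^{-j}$, and the first entry of the pair changes by less than $2^{-j}\eta$ in a prescribed norm of $S^p$. Denote the successive profiles by $F^{(j)}$.

The numbers $\mathcal Q(F^{(j)})$ are bounded. Also $|F^{(j)}|\le C\<v\>^{-p}$ uniformly in $j$, since velocities change by at most $1$. In particular $\int|F_0^{(j)}|^2dv$ is bounded, and so
\[
\sum_{j\ge1}\sum_{l\ge1}\kappa_0^{2l}\int_{|v|\le j}|F_l^{(j-1)}|^2dv<\infty .
\]
Thus $\int|F_l^{(j)}|^2dv\to0$ for each $l\ge1$. The modes $l>L$ contribute at most $\mathcal Q(F^{(j)})/L$ in total. Hence $\|F^{(j)}-F_0^{(j)}\|_{L^2}\to0$, and we stop after finitely many steps.
\end{proof}

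\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{T1}]
\emph{Step 1: weak damping on $\cZ$.}
By continuous dependence, the second bound in \eqref{defD} holds on $\cZ$ with a weak inequality. Hence
\begin{equation}\label{vel}
|V(t')-V(t)|\le\int_t^\infty\|E\|_\infty ds\le\frac1{1+t},\qquad t'\ge t .
\end{equation}
In particular, $f(t)\ls\<v\>^{-n}$ uniformly in $t$. The current is bounded, so $\pa_tE$ is bounded, and \eqref{vel} gives $\|E(t)\|_\infty\to0$.

For $\varphi\in C_c^\infty(\R)$, the integrals $\iint f(t)\varphi(v)\,dx\,dv=\iint\fin\,\varphi(V(t))\,dx\,dv$ converge as $t\to\infty$. The convergence is locally uniform in $\fin\in\cZ$. So the spatial average of $f(t)$ has a weak limit $f_\infty$, and $\fin\mapsto\int f_\infty\varphi\,dv$ is continuous on $\cZ$.

Any weak limit of translates $f(t_n+\cdot)$, with $t_n\to\infty$, solves the free transport equation for all real times. Its density is independent of $x$, because $E\to0$. Its Fourier transform at time zero therefore vanishes at all points $(k,kt)$ with $k\ne0$ and $t\in\R$, so the limit is homogeneous. Thus $f(t)\rightharpoonup f_\infty$, and
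\begin{equation}\label{defect}
\lim_{t\to\infty}\|f(t)-f_\infty\|_{L^2}^2=\|\fin\|_{L^2}^2-\|f_\infty\|_{L^2}^2 .
\end{equation}

\emph{Step 2: three families of open sets.}
For $n\ge1$ and a bounded interval $I$ with rational endpoints, define subsets of $\cZ$ by
\begin{align*}
\mathcal U_n&=\big\{\|\fin\|_{L^2}^2-\|f_\infty\|_{L^2}^2<1/n\big\},\\
\mathcal V_{n,I}&=\Big\{\Big|\int f_\infty\varphi\,dv\Big|>n\|\varphi\|_{H^{-1/n}}\text{ for some }\varphi\in C_c^\infty(I)\Big\},\\
\mathcal W_n&=\big\{t\|E(t)\|_{L^2}>n\text{ for some }t\big\}.
\end{align*}
By Step 1, $f_\infty$ is weakly continuous in $\fin$, so $\|f_\infty\|_{L^2}$ is lower semicontinuous. All these sets are open.

\emph{Step 3: density.}
Fix $\fin\in\cD$ and a Schwartz neighborhood of it, defined by $N$ derivatives and the weight $\<v\>^N$. Take $p=N+4$. Apply Lemma \ref{Lstart}, then Lemma \ref{Lexhaust}, then Lemma \ref{Ltail}. We obtain an exact pair $(\tilde u,E')$, with $\tilde u$ positive and Schwartz and $E'$ compactly supported. Its datum $\tilde u\circ\Phi_1^{-1}$ belongs to $\cD$.

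The field is never changed for $t\le1$, and $\Phi_1^{-1}$ has bounded derivatives. So this datum lies in the given neighborhood if the approximations are close enough. Its final state is the spatial average of $\tilde u\circ\Sigma_{E'}^{-1}$, and this profile is as close to $F'$ in $L^2$ as we wish. Properties (a), (b), (c) of Lemma \ref{Lexhaust} therefore place the datum in $\mathcal U_n$, $\mathcal V_{n,I}$, $\mathcal W_n$, respectively. Each of these sets is dense in $\cZ$.

\emph{Step 4: conclusion.}
By Baire's theorem, their intersection is a dense $G_\delta$ set. Let $\fin$ belong to it. By \eqref{defect}, $f(t)\to f_\infty$ in $L^2$. The uniform bound $f(t)\ls\<v\>^{-n}$ gives convergence in every $L^q$ with $1\le q<\infty$, and convergence of the entropy. Strong convergence preserves the distribution function. This proves (i).

Membership in all the sets $\mathcal V_{n,I}$ excludes $f_\infty\in H^\sigma(I)$. Since $f_\infty$ is homogeneous, $\|g(t)-f_\infty\|_{L^2}=\|f(t)-f_\infty\|_{L^2}\to0$. If $\|g(t)\|_{H^\sigma}$ were bounded along a sequence of times tending to infinity, then $f_\infty$ would belong to $H^\sigma$. This proves (ii). Membership in all the sets $\mathcal W_n$ gives (iii).
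\end{proof}

\end{document}
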